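\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{An explicit lower bound for the volume of klt varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Q{\mathbf{Q}}
\def\C{\mathbf{C}}
\def\Z{\mathbf{Z}}
\def\P{\mathbf{P}}
\def\eps{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\maketitle

We prove an explicit lower bound, in every dimension, for the volume of a klt complex projective variety with ample canonical class. Let $s_0,s_1,\ldots=2,3,7,43,1807,\ldots$ be Sylvester's sequence, and put $t_n=s_n-1$. Theorem \ref{main} says that every such $n$-fold satisfies
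$$\vol(K_X)\geq t_{n+2}^{-5n/2},$$
and that $|mK_X|$ is birational for all $m\geq t_{n+2}^{5/2}$. The same holds for every log canonical pair of general type with standard coefficients, and so for every smooth variety of general type.

Koll\'ar's pair with standard coefficients has volume $t_{n+2}^{-n}$, and this is conjectured to be the minimum \cite{Kollarlog}, \cite[Introduction]{HMXbir}. Our bound is the $5/2$ power of the conjectured one. Totaro, improving on his work with Wang, found klt varieties without boundary whose volume is larger than Koll\'ar's by a factor of only about $2^{2n+2}$ \cite{Totaro,TW}. Thus, for the smallest volume $v$ of a klt $n$-fold with ample canonical class,
$$(4+o(1))\,n\log s_n\leq \log(1/v)\leq 10\,n\log s_n.$$

We also obtain sharp results in low dimensions. Koll\'ar's conjecture holds for surfaces: the minimum volume is $1/1806^2$ (Theorem \ref{surfaces}). It holds for klt 3-fold pairs with a nonzero pluricanonical section of degree at most 1806 (Corollary \ref{threefolds}). Both use an inequality between the volume and the degree of the first section, valid in all dimensions (Theorem \ref{bottom}). We do not prove Koll\'ar's conjecture in full in any dimension greater than 2. Nor do we decide Totaro's conjectures on the exact minimum without boundary or on exceptional Fano varieties.

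The existence of a lower bound is due to Hacon--M\textsuperscript{c}Kernan, Takayama, and Tsuji for smooth varieties \cite{HM,Takayama,Tsuji}, and to Hacon--M\textsuperscript{c}Kernan--Xu for pairs \cite{HMXacc}. Those proofs give no value for the bound. For surfaces, Alexeev and Liu gave an explicit bound \cite[section 10]{AL}, and minima are known for several special classes; see \cite{LS} and its references. On the Fano side, Bie, Du, and Yu recently found the optimal exponent in the upper bound for anticanonical volumes, with an inexplicit leading constant \cite{BDY}.

The idea is to work on the cone $\Spec R$, where $R$ is the canonical ring, and to bound its Seshadri constant by induction. If the Seshadri constant is not too small, then $R$ has $n+1$ algebraically independent elements of small degree. A Jacobian construction turns these into a generically finite pluricanonical map, which bounds the volume from below. An upper bound for the same volume comes from Ambro and Ito's successive minima \cite{AI}. Each gap between two minima produces a subvariety of the cone, and that subvariety degenerates to a canonical cone of lower dimension. Comparing the two bounds completes the induction.

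Several ingredients come from earlier work. Applying subadjunction to centers through very general points is the strategy of \cite{HM,Takayama,Tsuji}. The differentiation argument is due to Ein--K\"uchle--Lazarsfeld \cite{EKL} and was developed by Nakamaye. Jet estimates at very general points also appear in recent work on nonvanishing \cite{survey}. The Jacobian construction is a form of Kapranov's logarithmic Gauss map \cite{Kapranov,Huh}. The use of Galois conjugation in Lemma \ref{66} is familiar from automorphisms of K3 surfaces \cite{Nikulin}.

\section{Background}

We work over $\C$ and follow \cite{Kollarsings} for singularities of pairs. Sylvester's sequence is given by $t_0=1$ and $t_{n+1}=t_n(t_n+1)$. Thus $t_3=42$, $t_4=1806$, and $t_5=3263442$.

A {\it standard pair} is a projective lc pair $(X,B)$ such that $K_X+B$ is big and each coefficient of $B$ is 1 or $1-1/b$ for a positive integer $b$. Its canonical ring is
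$$R(X,B)=\bigoplus_{m\geq 0}H^0(X,\lfloor m(K_X+B)\rfloor).$$
Its {\it bottom weight} is the least $m>0$ with $R_m\neq 0$. Let $v_n$ be the infimum of the volumes of standard pairs of dimension $n$. We have $v_0=1$ and $v_1=1/42$.

Koll\'ar's pair is $\P^n$ with $n+2$ general hyperplanes, of coefficients $1-1/s_i$ for $0\leq i\leq n+1$. Its canonical ring is $\C[x_0,\ldots,x_{n+1}]/(\sum x_i^{s_i})$, where $x_i$ has degree $t_{n+2}/s_i$. It has volume $t_{n+2}^{-n}$ and bottom weight $t_{n+1}$.

For an increasing sequence $F_m$ of finite-dimensional spaces of rational functions on a variety, put $\eps(F)=\limsup j_m/m$, where $j_m$ is the largest order of jets generated by $F_m$ at a general point. For the sections of the multiples of an ample $\Q$-divisor $H$, this is the Seshadri constant
$$\eps(H)=\inf_{C\ni y}\frac{H\cdot C}{\mult_yC}$$
at a very general point $y$ \cite[Theorem 5.1.17]{Laz}. Regard the elements of $R=R(X,B)$ as rational functions on $X\times A^1$, and define
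$$\sigma(X,B)=1/\eps(R_{\leq m}).$$
Let $c_d$ be the supremum of $\sigma(X,B)$ over standard pairs of dimension $d-1$. For a point, $R$ is a polynomial ring in one variable, and so $c_1=1$.

To bound $v_n$, $c_d$, or the degree of a birational pluricanonical map, it suffices to treat klt pairs with $K_X+B$ ample. Indeed, pass to a log resolution and give the exceptional divisors coefficient 1. Then replace every coefficient 1 by $1-1/b$ with $b$ large, and take the canonical model \cite{BCHM}. This replaces $R$ by a subring with the same fraction field.

The {\it log order} of a rational $m$-canonical form along a prime divisor is its order plus $m$. In a finite extension of function fields, it is multiplied by the ramification index.

We use the following facts about successive minima \cite[sections 2 and 3]{AI}. Part (3) is the differentiation lemma of \cite[Proposition 2.3]{EKL}.

\begin{theorem}
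\label{minima}
Let $H$ be an ample $\Q$-divisor on a projective variety $Y$ of dimension $d$, and let $y$ be a very general point. Let $\mathrm{Bs}(s)$ be the common zero set of the sections of $mH$ of order greater than $ms$ at $y$, over all $m$ with $mH$ Cartier. There are numbers $\eps_1\geq\cdots\geq\eps_d=\eps(H)$ with the following properties.

(1) For $1\leq i<d$ and $\eps_{i+1}\leq s<\eps_i$, the set $\mathrm{Bs}(s)$ has codimension $i$ at $y$.

(2) $H^d\leq d!\,\eps_1\cdots\eps_d$.

(3) Let $V$ be a component of $\mathrm{Bs}(s)$ through $y$, and let $s'>s$. Every section of $mH$ of order greater than $ms'$ at $y$ has order at least $m(s'-s)$ along $V$.
\end{theorem}

\section{The canonical cone}
\label{cone}

From now on, $(X,B)$ is a klt standard pair of dimension $n\geq 1$ with $L=K_X+B$ ample, unless stated otherwise. Write $d=n+1$, $R=R(X,B)$, and $\sigma=\sigma(X,B)$.

Let $Y=\Proj R[x]$, with $x$ of degree 1, and let $H=O_Y(1)$. Then $H^0(Y,mH)=R_{\leq m}$, and so
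$$H^d=\vol(L),\qquad \eps(H)=1/\sigma.$$
Let $P\to Y$ be the weighted blow-up of the vertex of $\Spec R$. The projection $\pi\colon P\to X$ has two disjoint sections, the exceptional divisor $X_0$ and the divisor at infinity $X_\infty\sim_{\Q}H$. Their complement $U$ is the punctured cone, and $X_\infty-X_0\sim_{\Q}\pi^*L$.

Since the coefficients are standard, $(X,B)$ is locally the quotient by some $\mu_r$ of a Gorenstein canonical variety $X'$, its index-one cover. Over such an open set, $P=(X'\times\P^1)/\mu_r$, where the coordinate $t$ on $\P^1$ has the same character as a generator $\eta$ of $K_{X'}$. This action is free in codimension 1. Hence $U$ is canonical, $(P,X_0+X_\infty)$ is lc, and
$$K_P+X_0+X_\infty=\pi^*L.$$
The forms $\eta\wedge dt/t^2$ glue to a form $\omega$ on $P$. It is homogeneous of degree $-1$, it generates $K_U$, and
\begin{equation}
\label{omega}
\dv(\omega)+X_0+X_\infty=X_\infty-X_0.
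\end{equation}
For $g\in R_m$, the form $g\omega^m$ is a regular section of $m(K_P+X_0+X_\infty)$. So it has nonnegative log order along every divisor over $P$.

\begin{lemma}
\label{functions}
The ring $R$ contains $d$ algebraically independent homogeneous elements of degree at most $(d+1)\sigma+1$.
\end{lemma}

\begin{proof}
Let $m$ be the least integer greater than $(d+1)\sigma$, and let $\mu\colon P'\to P$ be a log resolution of $(P,X_\infty)$. On the blow-up of a very general point, with exceptional divisor $E$, the divisor $m\mu^*X_\infty-(d+1)E$ is nef and big. By Kawamata--Viehweg vanishing, $K_{P'}+\lceil m\mu^*X_\infty\rceil$ generates 1-jets at that point. By (\ref{omega}), its sections have the form $f\omega$ with $f\in R_{\leq m}$. So $d$ homogeneous elements of $R_{\leq m}$ have independent differentials.
\end{proof}

\section{Generic finiteness from algebraically independent sections}

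\begin{theorem}
\label{gauss}
Let $g_1,\ldots,g_d\in R$ be algebraically independent and homogeneous, of degrees $a_1,\ldots,a_d$. Put $A=1+\sum a_i$. Then $R_{2A}$ defines a generically finite map on $X$. In particular, $\vol(L)\geq (2A)^{-n}$. Moreover, $R_m$ defines a birational map for every $m>4nA+1$.
\end{theorem}

The volume bound is sharp in every dimension. For Koll\'ar's pair, the elements $x_1,\ldots,x_{n+1}$ give $2A=t_{n+2}$.

\begin{proof}
(Theorem \ref{gauss}) Write $dg_1\wedge\cdots\wedge dg_d=J\omega$. Since $\omega$ generates $K_U$ and $R$ is normal, $J$ is a nonzero element of $R_A$. Replacing $g_i$ by any $f\in R$ in this formula shows that $J\,\partial f/\partial g_i\in R$. Therefore
$$h_0=J^2,\qquad h_i=g_iJ\,\frac{\partial J}{\partial g_i}\quad(1\leq i\leq d)$$
belong to $R_{2A}$. The ratios $u_i=h_i/h_0$ satisfy
\begin{equation}
\label{gradient}
\dlog J=\sum u_i\dlog g_i.
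\end{equation}
Let $F$ be a component of a very general fiber of $u\colon U\dashrightarrow A^d$, and let $r=\dim F$. We have to show that $r=1$.

Near a general point, the functions $\log g_i$ are analytic coordinates, and $u$ is the gradient of $\log J$. So the derivative of $u$ is a symmetric matrix, and its kernel is the annihilator of its image. That image is the tangent space to $u(U)$ at the point $u(F)$, which is constant along $F$. It follows that the $\C$-linear relations among the forms $\dlog g_i|_F$ make up a space of dimension $d-r$.

Linear relations among logarithmic differentials of rational functions are defined over $\Q$. Indeed, a relation forces the residues on a smooth compactification to vanish, which is a rational condition, and a function without zeros or poles is constant. So, after a monomial change of variables from $g$ to $(y_1,\ldots,y_{d-r},z_1,\ldots,z_r)$, the $y_j$ are constant on $F$. By (\ref{gradient}), some power $J^N$ agrees on $F$ with a constant times a Laurent monomial in $z$. There are countably many choices of exponents, so one choice works for all general fibers. The general fibers of $y$ and of $u$ then have the same components, and $J^N$ is a monomial in $z$ times an element algebraic over $\C(y)$.

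Put $\Omega=\dlog g_1\wedge\cdots\wedge\dlog g_d$ and $\psi_i=g_i(g_1\cdots g_d/J)^{a_i}$. Then
$$g_i\omega^{a_i}=\psi_i\Omega^{a_i},\qquad \psi_i^N=\gamma_iz^{m_i},$$
with $m_i\in\Z^r$ and $\gamma_i$ algebraic over $\C(y)$. A nonzero weight $w\in\Z^r$ defines a monomial valuation on $\C(y)(z)$, trivial on $\C(y)$. Extend it to a divisorial valuation on $\C(P)$. There $\Omega$ has log order 0 and $\gamma_i$ has order 0. Since $g_i\omega^{a_i}$ has nonnegative log order, $w\cdot m_i\geq 0$. This holds for all $w$, and so $m_i=0$.

Thus every $\psi_i$ is constant on $F$, and so is $g_i^{a_j}/g_j^{a_i}=\psi_i^{a_j}/\psi_j^{a_i}$. These ratios generate a field of transcendence degree $d-1$. Hence $r=1$.

Generic finiteness gives $\vol(L)\geq(2A)^{-n}$ and $\eps(L)\geq 1/(2A)$. If $m-1>4nA$, then Kawamata--Viehweg vanishing on a log resolution shows that $K_X+\lceil(m-1)L\rceil$ separates any two very general points. For standard coefficients this divisor equals $\lfloor mL\rfloor$.
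\end{proof}

\section{Subvarieties through a very general point of the cone}

Let $V\subset P$ be a subvariety of dimension $k$ through a very general point, with $0<k<d$. Let $V'$ be its normalization. On any normal model mapping to $V$, write $\partial$ for the reduced inverse image of $X_0+X_\infty$.

\begin{theorem}
\label{center}
Suppose that $V$ is an irreducible component of the base locus of a linear subsystem of $|mH|$, all of whose members have multiplicity at least $m\mu>0$ along $V$. Put $\lambda=(d-k)/\mu$. Then
$$\eps(H|_V)\geq\frac{1}{(1+\lambda)c_k}.$$
If $V$ is disjoint from $X_0$, and $\widetilde V$ is a log resolution of $(V',\partial)$, then
$$(1+\lambda)^kH^k\cdot V\geq\vol(K_{\widetilde V}+\partial)\geq v_{k-1}.$$
\end{theorem}

The bounds involve pairs of dimension $k-1$, one less than the dimension of $V$. This gain comes from the boundary at infinity, and it is what makes the induction work. We first need subadjunction with that boundary included.

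\begin{lemma}
\label{subadj}
Under the hypotheses of Theorem \ref{center}, the divisor
$$(\pi^*L+(\lambda+\delta)H)|_{V'}-(K_{V'}+\partial)$$
is $\Q$-linearly equivalent to an effective divisor whenever $\delta>0$ and $\lambda+\delta\in\Q$.
\end{lemma}

\begin{proof}
At the generic point of $V$, the base ideal has log canonical threshold at most $(d-k)/(m\mu)$. Take an average of many general members of the system and apply tie-breaking, using that $H$ is ample on $Y$. This gives an effective $\Delta\sim_{\Q}\lambda'H$ with $\lambda'<\lambda+\delta$ such that, near the generic point of $V$, the pair $(P,X_0+X_\infty+\Delta)$ is lc with a unique lc place $T$. The center of $T$ is $V$.

By Kawamata's subadjunction \cite{Kawamata}, in the form of \cite[Theorem 1.2 and Definition 1.3]{FH},
$$(K_P+X_0+X_\infty+\Delta)|_{V'}\sim_{\Q}K_{V'}+B_{V'}+M.$$
Here $M$ is the pushforward of a nef divisor, and $B_{V'}$ is effective. The coefficient of $B_{V'}$ along a prime divisor $D$ is 1 minus the threshold, over the generic point of $D$, of the pullback of $D$ to $T$ with its different. Since $H|_{V'}$ is big, it remains to show that $B_{V'}\geq\partial$.

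On a log resolution containing $T$, let $N$ be the union of the divisors with crepant coefficient at least 1. By the Koll\'ar--Shokurov connectedness theorem, the fibers of $N\to P$ are connected. Let $z$ be a general point of a component $D$ of $\partial$, with image $p\in P$. The fiber $T_z$ is open and closed in $T_p$, while $N_p$ meets the strict transform of $X_0+X_\infty$. So $T_z$ meets a component of $N$ other than $T$. The intersection has coefficient at least 1 in the different on $T$. It does not dominate $V'$, by the uniqueness of $T$, and so one of its components dominates $D$. Hence the coefficient of $D$ in $B_{V'}$ is at least 1.
\end{proof}

\begin{proof}
(Theorem \ref{center})

{\it Step 1: a form on $V$.} Since $V$ contains a very general point, a log resolution $(\widetilde V,\partial)$ is a member of a log smooth family that dominates $P$. After cutting down the base, we can assume that the total space maps generically finitely to $P$, and \'etale at the generic point of $\widetilde V$. Pull back $\omega$ and restrict it to $\widetilde V$ by adjunction. Log discrepancies of $(P,X_0+X_\infty)$ are nonnegative, and they are at least 1 over $U$. So (\ref{omega}) gives a rational $k$-form $\omega_V$ with
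\begin{equation}
\label{form}
\dv(\omega_V)+\partial=Z+(X_\infty-X_0)|_{\widetilde V},\qquad Z\geq 0.
\end{equation}
This persists on higher log resolutions and under pushforward. In particular, $\omega_V$ has positive log order along each divisor lying over $X_\infty$.

{\it Step 2: a boundary divisor.} We claim that there are a prime divisor $W$ on a birational model of $V$, lying over $X_\infty$, and a standard pair $(W,B_W)$ on its normalization, with the following property. The residues along $W$ of sections of $\bigoplus_jH^0(V',j(K_{V'}+\partial))$ include $h\cdot R(W,B_W)$, for some nonzero homogeneous $h\in R(W,B_W)$.

Suppose first that $\pi|_V$ is generically finite. By (\ref{form}), $K_{\widetilde V}+\partial$ is big. Let $\partial'$ be obtained from $\partial$ by lowering the coefficients over $X_0$ to $1-1/b$, with $b$ so large that $K_{\widetilde V}+\partial'$ is big. Subtracting a small multiple of $X_\infty|_{\widetilde V}$ and adding a general $\Q$-divisor in the same semiample class makes this pair klt. So $(\widetilde V,\partial')$ has a log canonical model $(V^c,\partial^c)$, by \cite{BCHM}.

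Since $X_\infty|_{\widetilde V}$ is big, some component $W$ of it survives on $V^c$. Let $B_W$ be the different on its normalization. By Shokurov's formula for the different, $(W,B_W)$ is a standard pair, and $K_W+B_W$ is ample. The residues of sections of $R(V^c,\partial^c)$ form a subring of $R(W,B_W)$. By ampleness, this subring is nonzero in all large degrees and contains all sections on the image of $W$ in large divisible degrees. So the extension of rings is finite and birational, and we take $h$ in its conductor.

Otherwise $V$ is a union of fibers of $\pi$. Let $X''$ be a resolution of $\pi(V)$ on which the pullback $L''$ of $L$ has fractional part with simple normal crossings. Let $P''\to V$ be the normalized pullback of $P$ to $X''$. As in section \ref{cone}, $K_{P''}+\partial$ is the pullback of $K_{X''}+B''$. Here $B''=\sum(1-1/b_D)D$, and $b_D$ is the denominator of $L''$ along $D$. By (\ref{form}), $K_{X''}+B''-L''$ is $\Q$-linearly equivalent to an effective divisor. So $(X'',B'')$ is a standard pair. Its pluricanonical sections pull back to $P''$ and push forward to $V'$. The claim holds with $W$ the section at infinity and $h=1$.

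{\it Step 3: degeneration to the cone over $W$.} Let $F_m$ be spanned by the rational functions $s/\omega_V^j$, where $0\leq j\leq m$ and $s\in H^0(V',j(K_{V'}+\partial))$. Choose local coordinates $(w,x)$ at a general point of $W=\{x=0\}$. By Step 1,
$$\omega_V=x^u(e(w)+O(x))\,dw\wedge dx/x$$
with $u>0$ and $e\neq0$. If $s$ has residue $f(w)(dw)^j$, then
$$s/\omega_V^j=x^{-uj}\big(f(w)e(w)^{-j}+O(x)\big).$$
Replace $x$ by $\tau x$, multiply by $\tau^{uj}$, and let $\tau\to0$. The limit is $f(w)T^j$, where $T=x^{-u}/e(w)$. The functions $(w,T)$ are local coordinates at a general point. By Step 2, the limits include $h\cdot R(W,B_W)_{\leq m-\deg h}$. Generating the jets of a given order is an open condition, and so
$$\eps(F)\geq 1/\sigma(W,B_W)\geq1/c_k.$$

{\it Step 4: comparison with $H$.} On $V'$, put $G=\dv(\omega_V)+\partial+X_0|_{V'}$. It is effective by (\ref{form}), and so $F_m\subset H^0(V',mG)$. By Lemma \ref{subadj}, $(1+\lambda+\delta)H-G$ is $\Q$-linearly equivalent to an effective divisor. Therefore $\eps(F)\leq(1+\lambda+\delta)\eps(H|_V)$. Letting $\delta\to0$ proves the first statement.

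Finally, suppose that $V$ is disjoint from $X_0$. Then we are in the first case of Step 2, with $\partial'=\partial$. The divisor $K_{V^c}+\partial^c$ is ample, and by (\ref{form}) it is linearly equivalent to an effective integral divisor containing $W$. So its volume is at least $(K_W+B_W)^{k-1}\geq v_{k-1}$. Its volume is at most $(1+\lambda)^kH^k\cdot V$, by the comparison with $H$.
\end{proof}

\section{Volume and bottom weight}

\begin{theorem}
\label{bottom}
Let $(X,B)$ be a klt standard pair of dimension $n\geq1$ and bottom weight $a$. Then
$$\vol(K_X+B)\geq\frac{v_{n-1}}{a(a+1)^n},\qquad \sigma(X,B)\leq(a+1)c_n.$$
In particular, if Koll\'ar's conjecture holds in dimension $n-1$, then it holds for klt pairs of dimension $n$ and bottom weight at most $t_{n+1}$.
\end{theorem}

Under that assumption, Koll\'ar's pair gives equality in the first inequality.

\begin{proof}
(Theorem \ref{bottom}) We can assume that $K_X+B$ is ample. Take $0\neq g\in R_a$ and a very general constant $c$. The divisor $D=\{g=cx^a\}$ on $Y$ belongs to $|aH|$ and misses the vertex. Let $V$ be a component of $D$. Theorem \ref{center} applies with $k=n$ and $\lambda=a$, and gives
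\begin{equation}
\label{Q}
a\vol(L)\geq H^n\cdot V\geq\frac{\vol(K_{\widetilde V}+\partial)}{(a+1)^n}\geq\frac{v_{n-1}}{(a+1)^n}.
\end{equation}
A curve $C$ through a very general point $y$ of $V$ either lies in $V$ or satisfies $aH\cdot C=D\cdot C\geq\mult_yC$. So $\eps(H)\geq\min\{1/a,\eps(H|_V)\}$. We have $c_n\geq1$, because a general orbit in a canonical cone has degree 1. This gives the second inequality. The last statement follows from $t_{n+2}=t_{n+1}(t_{n+1}+1)$.
\end{proof}

\section{Surfaces and 3-folds}

\begin{theorem}
\label{surfaces}
The minimum volume of a standard pair of dimension 2 is $1/1806^2$.
\end{theorem}

By Theorem \ref{bottom}, this implies:

\begin{corollary}
\label{threefolds}
A klt standard pair of dimension 3 and bottom weight at most 1806 has volume at least $1/3263442^3$. Equality holds for Koll\'ar's pair.
\end{corollary}

Totaro conjectures that a klt 3-fold with ample canonical class has bottom weight at most 793 \cite{Totaro}. If so, all such 3-folds have volume greater than $2.8\times10^{-20}$. His example has volume about $9.5\times10^{-18}$.

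\begin{lemma}
\label{66}
A klt standard pair of dimension 2 has bottom weight $a\leq66$.
\end{lemma}

\begin{proof}
Use the notation of the last proof. The divisor $\{g=c\}$ is birationally a cyclic cover of $X$ of degree $a$. It is irreducible, since otherwise $g$ would be a proper power in the normal ring $R$. So $\mu_a$ acts faithfully on $V$. We can define $\omega_V$ by $\omega=\omega_V\wedge\dlog g$. It transforms by a faithful character of $\mu_a$, and it is holomorphic on $\widetilde V$ by (\ref{form}).

Any holomorphic eigenform on $\widetilde V$ can be written as $f\omega_V$, where $f$ is a homogeneous rational function on $U$ of degree $m$ with $1\leq m\leq a$. Under the map $(V\cap U)\times G_m\to U$, the form $f\omega$ pulls back to a constant times
$$\tau^{m-1}f\omega_V\wedge\dlog\tau.$$
On $\widetilde V\times A^1$, this has at most a simple pole along $\tau=0$. So it has positive log order along every divisor over $\widetilde V\times A^1$, except possibly $\{\tau=0\}$ itself, which lies over $X_0$. Every prime divisor of $U$ has a center on $\widetilde V\times A^1$, because $g=c\tau^a$. Therefore $f$ has no poles on $U$, that is, $f\in R_m$. By the minimality of $a$, we have $m=a$.

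Thus $\mu_a$ acts on all of $H^{2,0}$ by one faithful character. The Galois conjugates of that character have the same multiplicity in $H^2$ of the minimal model. By Noether's formula,
$$\varphi(a)p_g\leq b_2=10+12p_g-8q-K^2\leq 22p_g,$$
where $\varphi$ is Euler's function. Hence $\varphi(a)\leq22$, which forces $a\leq66$.
\end{proof}

\begin{proof}
(Theorem \ref{surfaces}) Koll\'ar's pair has the stated volume. For the lower bound, we can assume that $(X,B)$ is klt. If $a\leq42$, apply Theorem \ref{bottom}. So assume that $43\leq a\leq66$, and put $Q=\vol(K_{\widetilde V}+\partial)$. By (\ref{Q}), it suffices to show that
\begin{equation}
\label{need}
Q\geq a(a+1)^2/1806^2.
\end{equation}
Since $11\cdot66\cdot67^2<1806^2$, we can assume that $Q<1/11$.

The surface $V\cap U$ is canonical, and $\omega_V$ generates its canonical sheaf. So on the log canonical model $V^c$ we have $K_{V^c}+\partial^c\sim\sum u_WW$, where $W$ runs over the boundary components and each $u_W$ is a positive integer. Then $Q=\sum u_W\deg(K_W+B_W)$.

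A standard pair of dimension 1 and degree less than $1/11$ is $\P^1$ with three orbifold points. The possible orders are listed below, with the degrees of two algebraically independent elements of the canonical ring.
$$\begin{array}{c|ccccc}
\text{orders}&(2,3,7)&(2,3,m),\ 8\leq m\leq13&(2,4,5)&(2,4,6)&(3,3,4)\\ \hline
(a_1,a_2)&(6,14)&(6,8)&(4,10)&(4,6)&(3,8)
\end{array}$$
To check the second row, note that $\lfloor a_i(K_W+B_W)\rfloor$ has degree 0 for $i=1,2$, and that the two fractional parts have different supports.

All these pairs are klt. By inversion of adjunction, the boundary components are disjoint. They support an ample divisor, so there is only one, $W$. Write $K_{V^c}+W\sim uW$. If $u\geq2$, then $\deg(K_W+B_W)<1/22$, which leaves $(2,3,7)$ and $(2,3,8)$. In those two cases $uW^2=1/\ell$, where $\ell$ is the least common multiple of the orders. Since $\ell W$ is Cartier, this is impossible for $u\geq2$. So $u=1$.

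Therefore $K_{V^c}\sim0$, and $V^c$ has Du Val singularities. It contains a rational curve, so it is a K3 surface. We have $H^1(V^c,mW)=0$ for all $m\geq0$. Hence the regular functions on $V^c-W$, filtered by pole order, have associated graded ring $R(W,B_W)$.

Let $\mu_b\subset\mu_a$ be the subgroup fixing $W$ pointwise. It acts on the $m$th graded piece by $\chi^m$, for a faithful character $\chi$. Lift the two elements in the table to eigenfunctions $g_1,g_2$, and put
$$A=1+a_1+a_2,\qquad J=\frac{dg_1\wedge dg_2}{\omega_V},\qquad \xi=a_1g_1\frac{\partial}{\partial g_1}+a_2g_2\frac{\partial}{\partial g_2}.$$
As in Theorem \ref{gauss}, the function $\Phi=J\xi(J)-AJ^2$ is regular off $W$. It has pole order at most $2A$ and character $\chi^{2A}$. Its term of order $2A$ vanishes by Euler's identity, and so its pole order is at most $2A-b$.

If $b>2A$, it follows that $\Phi=0$. Then the Lie derivative of $\omega_V$ along $\xi$ is $-\omega_V$, and so $\omega_V$ is exact on a Zariski open set. This is impossible for a nonzero holomorphic 2-form, because the kernel of restriction on $H^2$ is spanned by classes of curves. Hence $b\leq2A$.

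The group $\mu_a/\mu_b$ acts faithfully on $(W,B_W)$. It is trivial unless the orders are $(3,3,4)$, in which case it has order at most 2. Since $a>42$, the table leaves only $(3,3,4)$ with $a\leq48$. Then $Q=1/12$, and (\ref{need}) holds.
\end{proof}

\section{The volume bound in every dimension}

\begin{theorem}
\label{main}
Let $(X,B)$ be a projective lc pair of dimension $n\geq1$ with standard coefficients and $K_X+B$ big. Then
$$\vol(K_X+B)\geq t_{n+2}^{-5n/2},$$
and $\lfloor m(K_X+B)\rfloor$ defines a birational map for every $m\geq t_{n+2}^{5/2}$.
\end{theorem}

Koll\'ar's pair shows that neither occurrence of $5/2$ can be replaced by a number less than 1. The theorem also bounds the bottom weight of a klt $n$-fold with ample canonical class by $s_n^{10}$. Totaro's examples in even dimensions have bottom weight asymptotic to $\frac59s_n^2$ \cite{Totaro}.

The main step is a bound for the gaps between the successive minima $\eps_i$ of $(Y,H)$.

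\begin{lemma}
\label{gap}
Let $1\leq k<d$ and $i=d-k$. If $c_k\leq C<\sigma$, then
$$\eps_i-\eps_{i+1}\leq\frac{iC}{\sigma-C}.$$
\end{lemma}

\begin{proof}
Since $C\geq1$, the right side exceeds $1/\sigma$. So we can assume that $\eps_i-\eps_{i+1}>1/\sigma$. Choose $\mu$ with $1/\sigma<\mu<\eps_i-\eps_{i+1}$, and put $s'=\eps_{i+1}+\mu$. Let $V$ be a component of $\mathrm{Bs}(\eps_{i+1})$ of codimension $i$ through $y$. By Theorem \ref{minima}(1), it is also a component of $\mathrm{Bs}(s')$.

For a suitable $m$, the set $\mathrm{Bs}(s')$ is the base locus of the sections of $mH$ of order greater than $ms'$ at $y$. By Theorem \ref{minima}(3), these sections have order at least $m\mu$ along $V$. Theorem \ref{center} gives
$$\eps(H|_V)\geq\frac{1}{(1+i/\mu)C}.$$

Now let $y'$ be a very general point of $V$. It is also a very general point of $Y$, because $V$ contains $y$. If a curve $\Gamma\subset Y$ through $y'$ has $H\cdot\Gamma<\mu\mult_{y'}\Gamma$, then all the sections above vanish on $\Gamma$. So $\Gamma$ lies in $V$, the only component of their base locus through $y'$. Since $\eps(H)=1/\sigma<\mu$, this shows that $\eps(H|_V)=1/\sigma$.

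Therefore $\sigma\leq(1+i/\mu)C$, that is, $\mu\leq iC/(\sigma-C)$. Let $\mu$ tend to $\eps_i-\eps_{i+1}$.
\end{proof}

\begin{proof}
(Theorem \ref{main}) We can assume that $(X,B)$ is klt and $L$ is ample. Define
$$G_d=2d(d+1)+1,\qquad \Lambda_d=d!\,(d-1)!\,(3G_d/2)^{d-1},$$
and
$$C_1=1,\quad C_2=14,\quad C_3=938,\quad C_d=\Lambda_dC_1\cdots C_{d-1}\quad(d\geq4).$$
We show by induction that $c_d\leq C_d$. Put $e_k=\sigma\eps_{d-k}$, so that $e_0=1$. If $\sigma>C_{d-1}$, then Lemma \ref{gap} and Theorem \ref{minima}(2) give
\begin{equation}
\label{upper}
e_k\leq e_{k-1}+(d-k)C_k\frac{\sigma}{\sigma-C_k},\qquad \sigma^d\vol(L)\leq d!\,e_1\cdots e_{d-1}.
\end{equation}

Let $d=2$, and suppose that $\sigma>14$. Then $e_1\leq27/13$ and $\vol(L)\geq1/42$. So $\sigma^2\leq84\cdot27/13<14^2$, a contradiction. For $d=3$, Theorem \ref{bottom} and Lemma \ref{66} give $c_3\leq67\cdot14=938$.

Let $d\geq4$, and suppose that $\sigma>C_d$. Then $\sigma/(\sigma-C_k)<1.02$ for all $k<d$. We claim that $e_k\leq\frac32(d-k)C_k$. For $k=1$, this says $1+1.02(d-1)\leq\frac32(d-1)$, which holds. For $k\geq2$, it follows by induction from (\ref{upper}), since $C_k\geq14C_{k-1}$ gives $e_{k-1}\leq\frac{3}{14}(d-k)C_k$. Hence
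$$\sigma^d\vol(L)\leq d!\,(d-1)!\,(3/2)^{d-1}C_1\cdots C_{d-1}.$$
On the other hand, by Lemma \ref{functions} we can apply Theorem \ref{gauss} with
\begin{equation}
\label{A}
2A\leq2+2d((d+1)\sigma+1).
\end{equation}
This is at most $G_d\sigma$, and so $\vol(L)\geq(G_d\sigma)^{-(d-1)}$. The two bounds give $\sigma\leq C_d$, a contradiction. Thus $c_d\leq C_d$ for all $d$.

Since $C_d\geq2d+2$ for $d\geq2$, inequality (\ref{A}) now gives $2A\leq G_dC_d$ for every pair. By Theorem \ref{gauss}, both statements of the theorem follow from
\begin{equation}
\label{final}
2dG_dC_d\leq t_{d+1}^{5/2}.
\end{equation}
For $d=2$ and $d=3$, the left side is 728 and 140700, and (\ref{final}) holds.

For $d\geq4$, we first note that
$$\Lambda_d\Lambda_{d+2}\leq4\Lambda_{d+1}^2.$$
Indeed, the factorials contribute $(d+2)/d\leq3/2$ to the ratio. The function $(x-1)\log(3G_x/2)$ has second derivative at most $4/(x+\frac12)\leq8/9$ for $x\geq4$. And $\frac32e^{8/9}<4$.

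Put $\Pi_d=C_1\cdots C_d$, so that $\Pi_d=\Lambda_d\Pi_{d-1}^2$ for $d\geq4$. We claim that
$$4\Lambda_{d+2}\Pi_d\leq t_{d+2}^{5/2}\qquad(d\geq3).$$
For $d=3$, we have $\Pi_3=13132$ and $\Lambda_5<2.1\times10^{11}$. So the left side is less than $1.2\times10^{16}$, while $t_5^{5/2}>1.9\times10^{16}$. For $d\geq4$, induction gives
$$4\Lambda_{d+2}\Pi_d\leq(4\Lambda_{d+1}\Pi_{d-1})^2\leq t_{d+1}^5\leq t_{d+2}^{5/2}.$$
Therefore, for $d\geq4$,
$$C_d=\Lambda_d\Pi_{d-1}\leq\frac{\Lambda_d}{4\Lambda_{d+1}}\,t_{d+1}^{5/2}.$$
Since $\Lambda_{d+1}/\Lambda_d\geq d(d+1)G_d$, this proves (\ref{final}).
\end{proof}

\end{document}
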